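\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\mathsf{poly}}
\newcommand{\ov}{\mathsf{ov}}
\newcommand{\UD}{\mathsf{UD}}
\newcommand{\lc}{\mathsf{lc}}
\newcommand{\ini}{\mathsf{in}}
\newcommand{\spr}{\mathsf{sp}}
\newcommand{\ch}{\mathsf{ch}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{construction}[lemma]{Construction}

\title{Explicit and Efficiently Decodable Reed--Solomon Codes\\ for Insertions/Deletions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider Reed--Solomon codes under worst-case insertions and deletions (insdel errors).

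\smallskip
By the half-Singleton bound, a linear code of length $n$ and dimension $k\ge2$ corrects at most $n-2k+1$ insdel errors, and some Reed--Solomon codes are known to attain this number. For constant rate and a constant fraction of errors, however, it was open whether any Reed--Solomon code can be constructed, or decoded, in polynomial time. We show that both are possible, at a radius arbitrarily close to the bound. For every fixed $\eps>0$ and all large $k$, we deterministically construct an $[n,k]$ Reed--Solomon code and decode it from $n-(2+\eps)k$ insdel errors, in time polynomial in $n$. The field is large: a symbol has $\poly(n)$ bits.

\smallskip
The decoder still works if the symbols are also permuted arbitrarily. This gives a fully anonymous version of Shamir's secret sharing with polynomial-time reconstruction from any $(2+\eps)k$ unlabeled shares. Our construction takes the pseudorandom runs of zeros that Cheng, Guruswami, Haeupler and Li insert between the symbols of a linear code, and places them inside the evaluation points.
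\end{abstract}

\tableofcontents

\section{Introduction}

The behavior of Reed--Solomon (RS) codes under insertions and deletions has become much clearer since Cheng, Guruswami, Haeupler and Li \cite{CGHL} proved the half-Singleton bound for linear codes. In its finite form, the bound says that a linear $[n,k]$ code with $k\ge 2$ corrects at most $n-2k+1$ insdel errors.

The known results include (i) the existence of RS codes attaining the bound over fields of size $n^{O(k)}$ \cite{CST23}, (ii) random RS codes that come within $\eps n$ of it over fields of linear size \cite{CGLZ}, (iii) explicit optimal codes of dimension two over fields of size $O(n^3)$ \cite{CST24}, with fast decoders \cite{Sin,ZSZG}, and (iv) RS codes that attain or approach the bound even if the symbols are first permuted \cite{Con,ZSZG}.

At constant rate, none of this gives a code that can be run. The explicit constructions for general $k$ \cite{CST23,Liu,Con} use enormous fields. The one in \cite{CST23,Con} has size $n^{k^2((2k)!)^2}$, so a single symbol is exponentially long. Decoding is in a similar state. Banerjee, Con, Wachter-Zeh and Yaakobi \cite{BCWY} efficiently handle $\tau$ errors when $\tau k=O(n)$, which at constant rate means $\tau=O(1)$. Fan, Kuijper and Zhu \cite{FKZ} reach the half-Singleton bound for fixed $k$, in time $O(n^{k+3})$. Efficient decoding was posed as an open problem by Con, Shpilka and Tamo \cite{CST23}, and is restated as open in \cite{ZSZG}.

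There is a simple reason for the difficulty. Efficient insdel codes usually carry markers that let the decoder realign the received word, such as synchronization strings \cite{HS}. For linear codes, \cite{CGHL} use runs of zeros with pseudorandom lengths. An RS code has no room for markers, since any $k$ of its coordinates can take any values. The designer may only choose the field and the evaluation points.

Our observation is that this is enough room for the idea of \cite{CGHL}. We take the evaluation points to be polynomials in a variable $t$, whose expansions begin with runs of zeros of pseudorandom lengths. Evaluating a message polynomial distorts these runs, but it keeps their relative order at all but $k-1$ points. That is enough to locate the received symbols. RS codes against insdel errors, and errors that reorder the symbols, are not considered in \cite{CGHL}.

\subsection{Explicit construction}

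Our first result is a polynomial-time construction of RS codes that approach the half-Singleton bound.

\begin{theorem}[Explicit codes]\label{thm:code}
For every $0<\eps\le 1/2$ there is $k_0=\poly(1/\eps)$ with the following property. Given $k\ge k_0$ and $n\ge(2+\eps)k$, a deterministic algorithm running in time $n^{\poly(1/\eps)}$ outputs a field $\F_q$ of characteristic two with $\log q=O_\eps(n^9\log n)$, and $n$ distinct nonzero evaluation points. Any two distinct codewords of the resulting $[n,k]$ RS code have fewer than $(2+\eps)k$ symbols in common, counted with multiplicity and regardless of position.
\end{theorem}

The condition $k\ge k_0$ excludes only bounded dimensions. For those, the construction of \cite{CST23,Con} and exhaustive decoding already take polynomial time.

\subsection{Efficient decoding}

Our main result is a decoder for these codes.

\begin{theorem}[Decoding]\label{thm:dec}
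The code of Theorem~\ref{thm:code} has a deterministic decoder running in time $n^{\poly(1/\eps)}$. It recovers the message from any word obtained from the codeword by an arbitrary permutation and at most $n-(2+\eps)k$ insertions and deletions.
\end{theorem}

Taking $k=\lfloor(1-\delta)n/(2+\eps)\rfloor$ gives the following. By the half-Singleton bound, its rate is optimal up to $\eps$.

\begin{corollary}
For all fixed $\delta\in(0,1)$ and $\eps>0$ there is a family of RS codes of rate at least $\frac12(1-\delta)-\eps$ that can be constructed, encoded, and decoded from a $\delta$ fraction of insdel errors, all in deterministic polynomial time.
\end{corollary}

To our knowledge, no earlier family of RS codes with constant rate had either a polynomial-time construction or a polynomial-time decoder for a constant fraction of insdel errors. We stress two things that we do not achieve. We do not reach the exact radius $n-2k+1$, and our symbols have polynomial length, whereas logarithmic length suffices existentially \cite{CGLZ,ZSZG}.

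\subsection{Anonymous secret sharing}

A secret sharing scheme is \emph{fully anonymous} \cite{BGIJL} if the shares of an unauthorized set are uniform and independent, and reconstruction does not use the identities of the parties. Con \cite{Con} showed that Shamir's scheme \cite{Sha} can be made fully anonymous, with privacy against $k-1$ parties and reconstruction from $2k-1$. His reconstruction is by brute force, and he asked for an efficient algorithm. We give one, with a slightly larger threshold.

\begin{theorem}\label{thm:shamir}
Run Shamir's scheme with polynomials of degree less than $k$ at the evaluation points of Theorem~\ref{thm:code}. For every secret, any $k-1$ shares are uniform and independent. The secret can be computed, deterministically and in time $n^{\poly(1/\eps)}$, from any unordered list consisting of $e\ge0$ arbitrary field elements and the shares of at least $(2+\eps)k+e$ parties.
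\end{theorem}

\medskip\noindent\textbf{Outline.} Section~\ref{sec:overview} explains the ideas informally, and Section~\ref{sec:prelim} collects the tools. We construct the evaluation points in Section~\ref{sec:points}, prove Theorem~\ref{thm:code} in Section~\ref{sec:dist}, and prove Theorem~\ref{thm:dec} in Section~\ref{sec:dec}. Section~\ref{sec:shamir} treats secret sharing and Section~\ref{sec:open} lists open questions. Two routine proofs appear in Appendix~\ref{app}.

\section{Overview of our approach}\label{sec:overview}

We borrow two principles from the synchronization separator sequences of \cite{CGHL}. The length of a run of zeros can carry position information without breaking linearity. Also, lengths drawn with bounded independence admit no large monotone self-matching, a property that goes back to \cite{HS}.

\subsection{Runs of zeros inside the evaluation points}

We work over a rational function field $\F(t)$ and reduce modulo an irreducible polynomial of large degree at the end, as in the explicit construction of \cite{CST23}. Suppose that the expansion of $\alpha_i$ in powers of $t$ starts with $h(i)$ zeros, and call $h(i)$ the \emph{level} of position $i$. Let $F$ be a nonzero polynomial of degree less than $k$ with $F(0)=0$. The classical theory of Newton polygons gives a strictly increasing function $\varphi_F$ such that $F(\alpha_i)$ starts with at least $\varphi_F(h(i))$ zeros. The run is longer only when leading terms cancel, and this happens for at most $k-1$ positions.

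A single choice of levels says little, because the message decides where the cancellations occur. However, a polynomial in $t$ can be expanded around any point $\theta$. By the Chinese remainder theorem we can prescribe different levels at different points. So one list of evaluation points realizes a whole hash family of level functions, at a polynomial cost in degree.

\subsection{The distance}

Suppose that $F(\alpha_i)=G(\alpha_{\pi(i)})$ for many $i$. If $\pi(i)\neq i$ and neither side cancels, then $\varphi_F(h(i))=\varphi_G(h(\pi(i)))$. Such pairs of levels form a monotone matching, so they are rare for a suitable $h$. Nearly every other equation with $\pi(i)\ne i$ therefore uses one of the at most $2k$ cancellations of $F$ and $G$.

Fixed points of $\pi$ are roots of $F-G$, and counting them separately would give the bound $3k$. To get $2k$, we pay for the cancellations of all three polynomials from the slope of a single concave function.

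\subsection{The decoder}

The received symbols lie in a finite field, where runs of zeros have no meaning. We first compute all linear relations among them whose coefficients have low degree in $t$, and solve these relations over $\F(t)$. The parity checks of the surviving symbols are among the relations, wherever those symbols came from. One of the solutions is thus a corrupted codeword over $\F(t)$ with the same unknown positions. This step is in the spirit of lattice methods for hidden linear structure \cite{NS,BN}.

Next we guess the positions of a constant number of symbols, as in local list decoding \cite{STV}. They provide a threshold for the run length at each level, for every hash function at once. A position is a \emph{candidate} for a symbol if the symbol meets the threshold of that position for almost all hash functions.

Suppose that a genuine symbol has $u$ candidates. Its true position has the highest level among them for only about a $1/u$ fraction of the hash functions, as in min-wise hashing \cite{BCFM}. For almost all other hash functions the symbol must come from a cancellation. Cancellations are limited, so the sum of $1/u$ over $A$ genuine symbols is at least about $A-k$. We give weight $1/u$ to each candidate and run soft-decision decoding \cite{GS,KV}, which succeeds once $A$ exceeds the number of inserted symbols by a little more than $2k$. Soft-decision decoding was applied to insdel errors in \cite{BCWY}, with weights coming from a probabilistic channel.

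\section{Preliminaries}\label{sec:prelim}

\textbf{Notation.} We write $[n]=\{1,\dots,n\}$, and $[\![\,\cdot\,]\!]$ for an indicator. The \emph{spread} $\spr(P)$ of a nonzero polynomial $P$ is its largest exponent minus its smallest exponent. Thus $P$ has at most $\spr(P)$ nonzero roots.

\subsection{Edit distance and unordered distance}

\begin{definition}
The \emph{overlap} $\ov(x,y)$ of two strings is the size of the intersection of their multisets of symbols. Their \emph{unordered distance} is $\UD(x,y)=|x|+|y|-2\,\ov(x,y)$.
\end{definition}

This is the $\ell_1$ distance between the histograms of $x$ and $y$. It satisfies the triangle inequality, is unchanged by permutations, and changes by one under an insertion or a deletion. In particular it is at most the edit distance.

\subsection{Reed--Solomon codes}

The $[n,k]$ RS code with distinct evaluation points $x_1,\dots,x_n\in\F_q$ encodes a polynomial $f$ of degree less than $k$ as $(f(x_1),\dots,f(x_n))$. We use the Guruswami--Sudan algorithm with arbitrary multiplicities. Its root-finding step is deterministic in characteristic two \cite{RR,Ber}.

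\begin{theorem}[\cite{GS,KV}]\label{thm:kv}
Let $k\ge2$, let $q$ be a power of two, and let $M:\F_q^2\to\mathbb Z_{\ge0}$ be given by listing its nonzero values. In deterministic time polynomial in $k$, $\log q$ and $\sum M(x,u)$, one can find all $f\in\F_q[X]$ of degree less than $k$ such that
\[
\sum_x M(x,f(x))>\Big((k-1)\sum_{x,u}M(x,u)\big(M(x,u)+1\big)\Big)^{1/2}.
\]
\end{theorem}

\subsection{Hash families}

Families of functions are multisets, and probabilities refer to a uniformly random member.

\begin{theorem}[\cite{AGHP}]\label{thm:aghp}
Let $D$ be a power of two, $T\le n$ and $\rho>0$. There is a family of $(D^T\log n/\rho)^{O(1)}$ functions $[n]\to[D]$ such that the values at any set of at most $T$ points are within statistical distance $\rho$ of uniform. It can be listed in time polynomial in $n$ and its size.
\end{theorem}

We also use a $4$-wise independent family of $O(\max(n,B)^4)$ functions $[n]\to[B]$, for $B$ a power of two. It consists of the polynomials of degree at most three over a binary field, with truncated output.

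\subsection{Valuations and Newton polygons}

Let $\F$ be a finite field of characteristic two, let $K=\F(t)$, and fix $\theta\in\F$. A nonzero $z\in K$ has a Laurent expansion in powers of $t-\theta$. The exponent of its first nonzero term is the \emph{valuation} $v(z)$, and the coefficient of that term is $\lc(z)$. We set $v(0)=\infty$. If $z$ is a polynomial, then $v(z)$ is the length of the initial run of zeros in the expansion.

For $P=\sum_aP_aX^a\in K[X]$ and real $x$, put
\[
\varphi_P(x)=\min_a\big(v(P_a)+ax\big),
\]
so that $\varphi_0=\infty$. For $P\ne 0$ and an integer $\ell$, the \emph{initial form} $\ini_\ell P\in\F[X]$ is the sum of $\lc(P_a)X^a$ over all $a$ attaining the minimum at $x=\ell$. The following standard facts are proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:newton}
Let $P,Q\in K[X]$ be nonzero and of degree less than $k$.
\begin{enumerate}[label=(\alph*),itemsep=0pt]
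\item $\varphi_P$ is concave and piecewise linear, with slopes in $\{0,\dots,k-1\}$. It is strictly increasing if $P(0)=0$. At an integer $\ell$ its slope drops by $\spr(\ini_\ell P)$.
\item $\varphi_{P+Q}\ge\min(\varphi_P,\varphi_Q)$. If $\varphi_P(\ell)=\varphi_Q(\ell)=\varphi_{P+Q}(\ell)$, then $\ini_\ell(P+Q)=\ini_\ell P+\ini_\ell Q$.
\item If $v(\beta)=\ell$, then $v(P(\beta))\ge\varphi_P(\ell)$. The inequality is strict if and only if $\ini_\ell P$ vanishes at $\lc(\beta)$. In that case we say that $P$ \emph{cancels} at $\beta$.
\item Among nonzero elements $\beta$ with pairwise distinct pairs $(v(\beta),\lc(\beta))$, there are at most $k-1$ at which $P$ cancels.
\end{enumerate}
\end{lemma}

\section{Explicit construction of the evaluation points}\label{sec:points}

Fix $0<\eps\le1/2$. For the distance we use
\[
L=\lceil60/\eps\rceil,\qquad b=\text{the least power of two}\ge10^7L^4/\eps^2,\qquad k_0=10^6bL^5/\eps^2 .
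\]
For the decoder we use
\[
\eta=\eps/100,\quad T=\lceil1/\eta\rceil,\quad\rho=\eta/T,\quad D=\text{the least power of two}\ge T/\eta,\quad r=\lceil D/(\eta\rho)\rceil .
\]
Given $k\ge k_0$, let $\Lambda$ be the power of two with $\eps k/20<\Lambda\le\eps k/10$. Note that $D\le b\le\Lambda$ and $\eps k\ge8$.

We need a small set of leading coefficients in general position.

\begin{definition}\label{def:generic}
A set $\Gamma\subseteq\F\setminus\{0\}$ is \emph{generic} if all distinct nonzero $P,Q\in\F[X]$ of degree less than $k$ satisfy
\[
\sum_{\gamma\in\Gamma}\Big([\![P(\gamma)=0]\!]+[\![Q(\gamma)=0]\!]+[\![P(\gamma)=Q(\gamma)\ne0]\!]\Big)\le\spr(P)+\spr(Q)+1 .
\]
\end{definition}

\begin{lemma}\label{lem:generic}
There is $C_b=2^{O(b)}$ such that, if $|\F|\ge C_bk^3$, a generic set of size $b$ exists and can be found in time $|\F|^{O(b)}$.
\end{lemma}

The proof is in Appendix~\ref{app}. A \emph{profile} is a triple $(c,h,\gamma)$, consisting of a center $c\in[n]$, levels $h:[n]\to[\Lambda]$, and leading coefficients $\gamma:[n]\to\F\setminus\{0\}$.

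\begin{construction}[Evaluation points]\label{con:points}\leavevmode
\begin{enumerate}[itemsep=0pt]
\item Let $\cH_1$ be the family of Theorem~\ref{thm:aghp} with parameters $D,T,\rho$. Let $\cH_2$ be a $4$-wise independent family of $O_\eps(n^4)$ functions $[n]\to[\Lambda]\times[b]$. Put $p=n(|\cH_1|+|\cH_2|)$.
\item Let $\F$ be the smallest field of characteristic two with more than $\max(p,C_bk^3)$ elements. Find a generic set $\Gamma$ of size $b$ and identify it with $[b]$. Fix an injection $\xi:[n]\to\F\setminus\{0\}$.
\item List the \emph{decoding profiles} $(c,h,\xi)$ for $c\in[n]$, $h\in\cH_1$, and the \emph{distance profiles} $(c,h,\gamma)$ for $c\in[n]$, $(h,\gamma)\in\cH_2$. Assign distinct points $\theta\in\F$ to these $p$ profiles.
\item By Chinese remaindering, find $\alpha_1,\dots,\alpha_n\in\F[t]$ of degree less than $\Delta=(\Lambda+1)p$ such that, for every listed profile $(c,h,\gamma)$ and its point $\theta$,
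\[
\alpha_c\equiv0,\qquad\alpha_i\equiv\gamma(i)(t-\theta)^{h(i)}\ \ (i\ne c)\pmod{(t-\theta)^{\Lambda+1}} .
\]
\item Put $d=k^2\Delta$ and $m=2nd+1$. Find an irreducible $\Pi\in\F[t]$ of degree $m$ and let $\F_q=\F[t]/(\Pi)$. Output the reductions $\bar\alpha_1,\dots,\bar\alpha_n\in\F_q$.
\end{enumerate}
\end{construction}

Irreducible polynomials can be found in deterministic polynomial time in characteristic two \cite{Sho}, so the construction takes time $n^{\poly(1/\eps)}$. Since $p=O_\eps(n^5)$, we have $m=O_\eps(n^9)$ and $\log q=O_\eps(n^9\log n)$. A bar will always denote reduction modulo $\Pi$.

\begin{lemma}\label{lem:basic}\leavevmode
\begin{enumerate}[label=(\alph*),itemsep=0pt]
\item At the point of a listed profile $(c,h,\gamma)$, the element $\beta_i=\alpha_i-\alpha_c$ has $v(\beta_i)=h(i)$ and $\lc(\beta_i)=\gamma(i)$, for every $i\ne c$.
\item The points $\bar\alpha_i$ are distinct and nonzero.
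\item Let $B$ be a matrix over $\F[t]$ with at most $2n$ columns and entries of degree at most $d$. Every nonzero minor of $B$ has nonzero reduction. Hence the rank of $B$ over $K$ equals the rank of $\bar B$ over $\F_q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) restates the congruences. Every position is the center of some profile, so the $\alpha_i$ are distinct and nonzero. Their degrees are below $m$, which gives (b). For (c), a minor has degree at most $2nd<m$.
\end{proof}

\section{Distance of the code}\label{sec:dist}

We prove the distance bound over $K$, and transfer it to $\F_q$ at the end of the section.

\begin{theorem}\label{thm:distK}
Let $f,g\in K[X]$ have degree less than $k$. Let $S\subseteq[n]$ with $|S|\ge(2+\eps)k$, and let $\pi:S\to[n]$ be injective. If $f(\alpha_i)=g(\alpha_{\pi(i)})$ for all $i\in S$, then $f=g$.
\end{theorem}

Assume for a contradiction that $f\ne g$. Shrinking $S$, we may assume $|S|\le3k$. Neither polynomial is constant, since otherwise the other one would take the same value at $k$ or more points.

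Let $c$ be a fixed point of $\pi$ if there is one, and any position otherwise. Put $\beta_i=\alpha_i-\alpha_c$ and
\[
F(X)=f(X+\alpha_c)-f(\alpha_c),\qquad G(X)=g(X+\alpha_c)-f(\alpha_c),\qquad H=F+G .
\]
These three polynomials are nonzero, and $F(\beta_i)=G(\beta_{\pi(i)})$ for $i\in S$. We have $F(0)=0$. If $\pi$ has a fixed point, then also $G(0)=H(0)=0$.

\subsection{Choosing a profile with no large self-matching}

The edges $i\to\pi(i)$ form disjoint paths and cycles, including loops. Related decompositions are used in \cite{CGLZ,Con}. Delete the at most two edges that touch $c$. Then delete every $L$-th edge of each path, after first deleting one edge from each cycle with more than $L$ edges. This removes at most $2|S|/L\le\eps k/10$ further edges, and leaves components with at most $L$ vertices and at most $L$ edges.

Let $V$ be the set of vertices on the remaining edges. Let $\cP$ be the set of ordered pairs of distinct vertices in a common component. Then $|V|\le6k$ and $|\cP|\le6kL$. A \emph{chain} is a subset of $[\Lambda]^2$ that is totally ordered by coordinatewise comparison.

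\begin{lemma}\label{lem:selfmatch}
Some $(h,\gamma)\in\cH_2$ has the following two properties.
\begin{enumerate}[label=(\roman*),itemsep=0pt]
\item At most $\eps k/(10L)$ vertices $i\in V$ share their pair $(h(i),\gamma(i))$ with another vertex of $V$.
\item For every chain, at most $\eps k/(90L)$ pairs $(i,i')\in\cP$ have $(h(i),h(i'))$ in the chain.
\end{enumerate}
\end{lemma}

\begin{proof}
The expected number of vertices counted in (i) is at most $|V|^2/(\Lambda b)\le720k/(\eps b)$.

Split $[\Lambda]$ into $b$ equal intervals, and hence $[\Lambda]^2$ into $b^2$ cells. Let $Y_\omega$ be the number of pairs $(i,i')\in\cP$ with $(h(i),h(i'))$ in cell $\omega$. Two pairs from different components involve four distinct vertices, so they land in the same cell with probability $b^{-2}$. A component contains at most $L^2$ pairs. Therefore
\[
\mathbb E\sum_\omega Y_\omega^2\le|\cP|^2/b^2+|\cP|L^2\le36k^2L^2/b^2+6kL^3 .
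\]
By Markov's inequality, some member of $\cH_2$ keeps both quantities within three times these bounds. Property (i) follows from the choice of $b$. A chain meets fewer than $2b$ cells, so by Cauchy--Schwarz the number of pairs in it is at most
\[
\Big(2b\sum_\omega Y_\omega^2\Big)^{1/2}\le k\Big(\frac{216L^2}{b}+\frac{36bL^3}{k}\Big)^{1/2}\le\frac{\eps k}{L}\Big(\frac{216}{10^7}+\frac{36}{10^6}\Big)^{1/2}\le\frac{\eps k}{90L}.\qedhere
\]
\end{proof}

Fix this $(h,\gamma)$, and take all valuations at the point of the profile $(c,h,\gamma)$. A pair $(i,i')\in\cP$ is a \emph{$(P,Q)$-tie} if $\varphi_P(h(i))=\varphi_Q(h(i'))$. If $\varphi_P$ is strictly increasing, then the set $\{(\ell,\ell'):\varphi_P(\ell)=\varphi_Q(\ell')\}$ is a chain, because $\varphi_Q$ is nondecreasing. So (ii) bounds the number of $(P,Q)$-ties.

Discard every component that contains a vertex counted in (i) or an $(F,G)$-tie. If $\pi$ has a fixed point, then $\varphi_F,\varphi_G,\varphi_H$ are all strictly increasing, and we discard the components containing a $(P,Q)$-tie for any of the nine choices of $P,Q\in\{F,G,H\}$. In either case we discard at most $2\eps k/(10L)$ components. The number $\nu$ of surviving edges thus satisfies
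\begin{equation}\label{eq:lower}
\nu\ge(2+\eps)k-2-\tfrac{3}{10}\eps k=2k-2+\tfrac7{10}\eps k .
\end{equation}

\subsection{The case without fixed points}

Suppose that $\pi$ has no fixed point. For a surviving edge $i\to\pi(i)$ we have $F(\beta_i)=G(\beta_{\pi(i)})$, while $\varphi_F(h(i))\ne\varphi_G(h(\pi(i)))$. So $F$ cancels at $\beta_i$ or $G$ cancels at $\beta_{\pi(i)}$. Surviving vertices have distinct pairs $(h(i),\gamma(i))$, so Lemma~\ref{lem:newton}(d) gives $\nu\le2k-2$. This contradicts \eqref{eq:lower}.

\subsection{The case with a fixed point}

Now suppose that $\pi(c)=c$. The set $E=\{0,F,G,H\}$ is a two-dimensional vector space over $\F_2$. Define
\[
\Phi=\min(\varphi_F,\varphi_G,\varphi_H)+\max(\varphi_F,\varphi_G,\varphi_H).
\]

\begin{lemma}\label{lem:concave}
For each $\ell\in[\Lambda]$ there are distinct $P_\ell,Q_\ell\in\{F,G,H\}$ such that $\varphi_{P_\ell}(\ell)$ and $\varphi_{Q_\ell}(\ell)$ are, respectively, the minimum and the maximum of $\varphi_F(\ell),\varphi_G(\ell),\varphi_H(\ell)$, and
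\[
\sum_{\ell\in[\Lambda]}\big(\spr(\ini_\ell P_\ell)+\spr(\ini_\ell Q_\ell)\big)\le2k-2 .
\]
\end{lemma}

\begin{proof}
Each of $F,G,H$ is the sum of the other two. By Lemma~\ref{lem:newton}(b), the minimum of the three functions is attained at least twice at every real $x$. Hence $\Phi(x)=\varphi_P(x)+\varphi_Q(x)$ whenever $P\ne Q$ and at least one of them attains the maximum at $x$.

Fix $x$. By piecewise linearity, one of the three polynomials attains the maximum on a small interval $[x-\zeta,x]$, and one attains it on $[x,x+\zeta]$. Choose a pair $\{P,Q\}$ that includes both. Then $\Phi=\varphi_P+\varphi_Q$ on a neighborhood of $x$.

It follows that $\Phi$ is concave, with slopes between $0$ and $2k-2$. For $x=\ell$, call the pair $P_\ell,Q_\ell$, with $Q_\ell$ attaining the maximum at $\ell$. The slope of $\Phi$ drops at $\ell$ by $\spr(\ini_\ell P_\ell)+\spr(\ini_\ell Q_\ell)$, and the drops sum to at most $2k-2$.
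\end{proof}

The \emph{scales} of a vertex $i$ are the integers $\varphi_P(h(i))$ for $P\in\{F,G,H\}$. Distinct vertices of a surviving component have no scale in common. For a scale $s$ of $i$, define the $\F_2$-spaces
\[
E_{i,s}=\{P\in E:\varphi_P(h(i))>s\},\qquad C_{i,s}=\{P\in E:\varphi_P(h(i))\ge s,\ v(P(\beta_i))>s\}.
\]
We have $E_{i,s}\subseteq C_{i,s}$ by Lemma~\ref{lem:newton}(c). The \emph{charge} of $i$ is $\ch(i)=\sum_s\dim(C_{i,s}/E_{i,s})$, summed over the distinct scales of $i$. It counts the independent cancellations at $\beta_i$.

\begin{lemma}\label{lem:chargelow}
The total charge of a surviving component is at least its number of edges.
\end{lemma}

\begin{proof}
Let $W$ be the $\F_2$-space of tuples $(R_i)$, with one $R_i\in E$ for each vertex of the component, such that $\sum_iR_i(\beta_i)=0$. An edge $i\to\pi(i)$ gives an element of $W$: put $F$ at $i$ and add $G$ at $\pi(i)$. In the basis $F,G$ at each vertex, different edges use disjoint coordinates. So $\dim W$ is at least the number of edges.

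For an integer $s$, let $W_s$ consist of the tuples in $W$ with $\varphi_{R_i}(h(i))\ge s$ for all $i$. These spaces decrease from $W$ to $0$ as $s$ grows. If $s$ is not a scale of any vertex, then $W_s=W_{s+1}$.

Otherwise $s$ is a scale of exactly one vertex $i$. Take a tuple in $W_s$. For every $i'\ne i$ we have $v(R_{i'}(\beta_{i'}))\ge\varphi_{R_{i'}}(h(i'))>s$. The sum of all terms is zero, so $v(R_i(\beta_i))>s$ as well, that is, $R_i\in C_{i,s}$. The linear map $W_s\to C_{i,s}/E_{i,s}$ that sends the tuple to the class of $R_i$ has kernel $W_{s+1}$. Hence $\dim W_s-\dim W_{s+1}\le\dim(C_{i,s}/E_{i,s})$. Summing over $s$ proves the lemma.
\end{proof}

\begin{lemma}\label{lem:chargeup}
The surviving vertices of level $\ell$ have total charge at most $\spr(\ini_\ell P_\ell)+\spr(\ini_\ell Q_\ell)+1$.
\end{lemma}

\begin{proof}
Write $P=\ini_\ell P_\ell$ and $Q=\ini_\ell Q_\ell$. Let $i$ be a surviving vertex of level $\ell$, and write $\gamma=\gamma(i)$. Different such vertices have different values $\gamma\in\Gamma$.

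Suppose first that $\varphi_{P_\ell}(\ell)<\varphi_{Q_\ell}(\ell)$, so that $i$ has two scales. At the smaller scale, $E_{i,s}=\{0,Q_\ell\}$, and $C_{i,s}$ is larger exactly when $P_\ell$ cancels at $\beta_i$. At the larger scale, $E_{i,s}=0$, and $C_{i,s}$ is larger exactly when $Q_\ell$ cancels at $\beta_i$. Thus $\ch(i)=[\![P(\gamma)=0]\!]+[\![Q(\gamma)=0]\!]$, and the charges sum to at most $\spr(P)+\spr(Q)$.

Otherwise $i$ has a single scale. By Lemma~\ref{lem:newton}(b), the initial forms of the three nonzero elements of $E$ are $P$, $Q$ and $P+Q$. In particular $P\ne Q$. The charge is the dimension of the subspace of $E$ whose nonzero elements cancel at $\beta_i$, namely
\[
\ch(i)=[\![P(\gamma)=0]\!]+[\![Q(\gamma)=0]\!]+[\![P(\gamma)=Q(\gamma)\ne0]\!].
\]
The bound follows because $\Gamma$ is generic.
\end{proof}

Lemmas~\ref{lem:concave}, \ref{lem:chargelow} and \ref{lem:chargeup} give $\nu\le2k-2+\Lambda\le2k-2+\eps k/10$. This contradicts \eqref{eq:lower} and completes the proof of Theorem~\ref{thm:distK}.

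\begin{proof}[Proof of Theorem~\ref{thm:code}]
The running time, the field size and the distinctness of the points were established in Section~\ref{sec:points}. Suppose that the codewords of $f,g\in\F_q[X]$ have overlap at least $(2+\eps)k$. Then $f(\bar\alpha_i)=g(\bar\alpha_{\pi(i)})$ on a set $S$ of at least that size, for some injective $\pi$.

Let $B$ be the matrix over $\F[t]$ of the corresponding equations at the points $\alpha_i$, with the $2k$ coefficients of the two polynomials as unknowns. Let $B'$ be $B$ together with $k$ rows stating that the two polynomials are equal. By Theorem~\ref{thm:distK}, $B$ and $B'$ have the same rank over $K$. By Lemma~\ref{lem:basic}(c), $\bar B$ and $\bar B'$ have the same rank, and hence the same kernel. So $f=g$.
\end{proof}

\section{Polynomial-time decoding}\label{sec:dec}

\subsection{Lifting the received word}

The following lemma moves the problem to $K$. The lifted word need not reduce to $y$. We only need it to have its codeword symbols in the same places.

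\begin{lemma}\label{lem:lift}
Given $y\in\F_q^N$ with $N\le2n$, one can compute in polynomial time at most $N$ vectors in $\F[t]^N$, called \emph{lifts}, with the following property. Let $f\in\F_q[X]$ be nonconstant of degree less than $k$. Let $S\subseteq[n]$ with $|S|>k$, and let $J:S\to[N]$ be injective with $y_{J(i)}=f(\bar\alpha_i)$ for all $i\in S$. Then there are a lift $w$ and a nonconstant $\hat f\in K[X]$ of degree less than $k$ such that $w_{J(i)}=\hat f(\alpha_i)$ for all $i\in S$.
\end{lemma}

\begin{proof}
The set
\[
\mathcal R=\Big\{u\in\F[t]^N:\ \deg u_j\le d\text{ for all }j,\ \ \sum_j\bar u_jy_j=0\Big\}
\]
is the solution space of a linear system over $\F$ of polynomial size. Compute a basis, and let $B$ be the matrix with these rows. Let $\kappa$ be the rank of $B$ over $K$, and choose a $\kappa\times\kappa$ submatrix with determinant $\Theta\ne0$, where $\Theta=1$ if $\kappa=0$.

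Cramer's rule gives $N-\kappa$ vectors of $\F[t]^N$ in the kernel of $B$. Their entries are zero or minors of $B$, and their restrictions to the $N-\kappa$ unchosen columns form $\Theta$ times the identity matrix. These vectors are the lifts. By Lemma~\ref{lem:basic}(c), $\bar\Theta\ne0$ and $\bar B$ has rank $\kappa$. So the reductions of the lifts form a basis of the kernel of $\bar B$, which contains $y$.

Since $f$ is nonconstant and $|S|>k$, there are $i,i'\in S$ with $y_{J(i)}\ne y_{J(i')}$. Hence some lift $w$ has $w_{J(i)}\ne w_{J(i')}$.

Now take any $k+1$ positions of $S$, and consider the determinant with rows $(1,\alpha_i,\dots,\alpha_i^{k-1},Y_{J(i)})$. It is a linear form in the variables $Y_j$. Its coefficients are Vandermonde determinants, of degree at most $\binom k2\Delta\le d$. Its reduction vanishes at $Y=y$, so its coefficient vector lies in $\mathcal R$, and the form vanishes at $Y=w$. This holds for all $k+1$ positions of $S$, so the values $w_{J(i)}$, $i\in S$, lie on one polynomial $\hat f$ of degree less than $k$. It is nonconstant by the choice of $w$.
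\end{proof}

\subsection{Construction}

\begin{construction}[Decoding]\label{con:dec}
The input is $y\in\F_q^N$ with $N\le2n$.
\begin{enumerate}[itemsep=2pt]
\item Start a list with the constant polynomials $y_1,\dots,y_N$. Compute the lifts of $y$.
\item For every lift $w$, and every choice of pairs $(c,j_0),(a_1,j_1),\dots,(a_r,j_r)\in[n]\times[N]$ with all $a_s\ne c$, do the following.
\begin{enumerate}[itemsep=2pt]
\item Put $z_j=w_j-w_{j_0}$. For $h\in\cH_1$, let $v_h$ be the valuation at the point of the profile $(c,h,\xi)$. For $\ell\in[D]$, compute the threshold
\[
\tau_h(\ell)=\min\{v_h(z_{j_s}):s\in[r],\ h(a_s)=\ell\},\qquad\text{where }\min\emptyset=\infty .
\]
\item Say that $(i,j)$ \emph{fails} at $h$ if $v_h(z_j)<\tau_h(h(i))$. Let $U_j$ be the set of positions $i\ne c$ such that $(i,j)$ fails for at most a $\rho$ fraction of $h\in\cH_1$.
\item Let $M(\bar\alpha_i,u)$ be the maximum of $\lfloor2n/|U_j|\rfloor$ over all $j$ with $y_j=u$ and $i\in U_j$. Let $M$ be zero at all other points. Run the algorithm of Theorem~\ref{thm:kv} and add its output to the list.
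\end{enumerate}
\item Output a polynomial of the list whose codeword is within unordered distance $n-(2+\eps)k$ of $y$.
\end{enumerate}
\end{construction}

Step 2 has at most $N(nN)^{r+1}$ iterations, each of which takes polynomial time. The total time is $n^{\poly(1/\eps)}$.

\subsection{Analysis}

Let $x$ be the codeword of $f$, and suppose that $\UD(x,y)\le n-(2+\eps)k$. Put $A=\ov(x,y)$ and $e=N-A$. The assumption says that
\begin{equation}\label{eq:radius}
A-e\ge(2+\eps)k .
\end{equation}
In particular $N\le2A\le2n$. We must show that $f$ enters the list. This is clear if $f$ is constant, so assume it is not.

Choose $S\subseteq[n]$ of size $A$ and an injection $J:S\to[N]$ with $y_{J(i)}=f(\bar\alpha_i)$. Let $w$ and $\hat f$ be as in Lemma~\ref{lem:lift}. Fix any $c\in S$, and put $j_0=J(c)$ and $S'=S\setminus\{c\}$. We consider only the iterations that use this $w,c,j_0$ and have $a_s\in S'$, $j_s=J(a_s)$ for all $s\in[r]$.

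Put $F(X)=\hat f(X+\alpha_c)-\hat f(\alpha_c)$ and $\beta_i=\alpha_i-\alpha_c$. Then $F\ne0$, $F(0)=0$, and $z_{J(i)}=F(\beta_i)$ for $i\in S'$. Call $i\in S'$ \emph{retained} if $i\in U_{J(i)}$.

\begin{lemma}\label{lem:complete}
For some choice of $a_1,\dots,a_r\in S'$, all but at most $\eta A$ positions of $S'$ are retained.
\end{lemma}

\begin{proof}
Fix $h$, and draw $a_0,a_1,\dots,a_r$ independently and uniformly from $S'$. The pair $(a_0,J(a_0))$ fails at $h$ only if $v_h(z_{J(a_0)})$ is strictly smaller than $v_h(z_{J(a_s)})$ for every other index $s$ with $h(a_s)=h(a_0)$. At each of the $D$ levels, at most one of the $r+1$ indices can be such a strict minimum. By symmetry, the probability of failure is at most $D/(r+1)\le\eta\rho$.

Average over $h$. For some $a_1,\dots,a_r$, the pair $(i,J(i))$ fails at $h$ with probability at most $\eta\rho$ over uniform $i\in S'$ and $h\in\cH_1$. By Markov's inequality, at most $\eta|S'|$ positions fail for more than a $\rho$ fraction of $h$.
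\end{proof}

Fix this choice, and let $S''$ be the set of retained positions. For $i\in S'$, let $p_i$ be the fraction of $h\in\cH_1$ for which $F$ does not cancel at $\beta_i$ with respect to $v_h$. Since $\xi$ is injective, Lemma~\ref{lem:newton}(d) applies to every $h$ and gives
\begin{equation}\label{eq:budget}
\sum_{i\in S'}p_i\ge(A-1)-(k-1)=A-k .
\end{equation}

The next lemma is the heart of the analysis. A symbol can have many candidate positions only if it usually comes from a cancellation.

\begin{lemma}\label{lem:sound}
Every $i\in S''$ satisfies $1/|U_{J(i)}|\ge p_i-3\eta$.
\end{lemma}

\begin{proof}
Write $j=J(i)$. Fix $h$, and let $\varphi_F$ refer to $v_h$. By Lemmas~\ref{lem:basic}(a) and \ref{lem:newton}(c), every threshold satisfies $\tau_h(\ell)\ge\varphi_F(\ell)$. Suppose that $F$ does not cancel at $\beta_i$, and that $h(i')>h(i)$. Since $\varphi_F$ is strictly increasing,
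\[
v_h(z_j)=\varphi_F(h(i))<\varphi_F(h(i'))\le\tau_h(h(i')),
\]
so $(i',j)$ fails at $h$.

Choose $U\subseteq U_j$ with $i\in U$ and $|U|=u=\min(|U_j|,T)$. We have shown that whenever $F$ does not cancel at $\beta_i$, either $h(i)\ge h(i')$ for all $i'\in U$, or $(i',j)$ fails at $h$ for some $i'\in U\setminus\{i\}$.

For independent uniform levels, the first event has probability at most $1/u+(u-1)/D$, the second term accounting for equal levels. For $h\in\cH_1$ the probability is at most $\rho$ larger. The second event has probability at most $(u-1)\rho$, by the definition of $U_j$. Hence
\[
p_i\le\frac1u+\frac TD+T\rho\le\frac1u+2\eta\le\frac1{|U_j|}+3\eta.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:score}
In the chosen iteration, the algorithm of Theorem~\ref{thm:kv} outputs $f$.
\end{lemma}

\begin{proof}
Put $\sigma=\sum_{i\in S''}1/|U_{J(i)}|-1$ and $e'=e+3+\eta A$. By \eqref{eq:budget} and Lemmas~\ref{lem:complete} and \ref{lem:sound},
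\begin{equation}\label{eq:sigma}
\sigma\ge(1-4\eta)A-k-1 .
\end{equation}
The score of $f$ satisfies
\[
\sum_{i\in[n]}M(\bar\alpha_i,f(\bar\alpha_i))\ge\sum_{i\in S''}\Big(\frac{2n}{|U_{J(i)}|}-1\Big)\ge2n\sigma .
\]
In the following sums, $j$ ranges over the indices with $U_j\neq\emptyset$. At most $N-|S''|\le e+1+\eta A$ of them lie outside $J(S'')$, so $\sum_j1/|U_j|\le\sigma+e+2+\eta A$. Each nonzero value of $M$ comes from a different pair $(i,j)$ with $i\in U_j$. Using $N\le2n$, we get
\[
\sum M(M+1)\le\sum_j|U_j|\cdot\frac{2n}{|U_j|}\Big(\frac{2n}{|U_j|}+1\Big)\le(2n)^2\Big(\sum_j\frac1{|U_j|}+1\Big)\le(2n)^2(\sigma+e').
\]
It therefore suffices to show that $\sigma>0$ and $\sigma^2>(k-1)(\sigma+e')$.

Suppose that $A\le10k$. By \eqref{eq:radius} and \eqref{eq:sigma},
\[
\sigma-e'\ge(A-e)-k-4-5\eta A\ge k+\eps k-4-\eps k/2\ge k .
\]
So $\sigma^2\ge\sigma k+\sigma e'>(k-1)(\sigma+e')$.

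Suppose that $A>10k$. Then \eqref{eq:sigma} gives $\sigma\ge A/2>5k$, and \eqref{eq:radius} gives $e'\le2A\le4\sigma$. So $(k-1)(\sigma+e')\le5(k-1)\sigma<\sigma^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dec}]
A permutation and at most $n-(2+\eps)k$ insdel errors leave $\UD(x,y)\le n-(2+\eps)k$. By Lemma~\ref{lem:score}, the list contains $f$. Suppose that a codeword $x'$ passes the test in Step 3. Then $\UD(x,x')\le2n-2(2+\eps)k$, that is, $\ov(x,x')\ge(2+\eps)k$. By Theorem~\ref{thm:code}, $x'=x$. So the output is $f$.
\end{proof}

\section{Anonymous Shamir secret sharing}\label{sec:shamir}

The connection between RS codes and anonymous secret sharing is due to Con \cite{Con}. To share a secret $s\in\F_q$, the dealer picks a uniformly random polynomial $f$ of degree less than $k$ with $f(0)=s$. Party $i$ receives $f(\bar\alpha_i)$ and no label.

\begin{proof}[Proof of Theorem~\ref{thm:shamir}]
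The points $0,\bar\alpha_1,\dots,\bar\alpha_n$ are distinct. For a fixed secret, interpolation therefore gives a bijection between the dealer's polynomials and the values of any $k-1$ shares. So these shares are uniform and independent.

A list of $A\ge(2+\eps)k+e$ shares and $e$ other elements arises from the codeword of $f$ by a permutation, $n-A$ deletions and $e$ insertions. The number of insdel errors is at most $n-(2+\eps)k$. Theorem~\ref{thm:dec} recovers $f$, and hence $s$.
\end{proof}

\section{Conclusion and Open Questions}\label{sec:open}

Reed--Solomon codes can be constructed and decoded in polynomial time at essentially the best trade-off between rate and insdel errors that any linear code allows. The position information that other efficient codes keep in markers can be stored in the evaluation points, where it survives even an arbitrary reordering. Several questions remain.

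\begin{itemize}
\item Can the same be done over fields of polynomial size? Our lifting step needs the extension degree to exceed the degrees of the parity checks, so it inherently uses long symbols.
\item Can one construct RS codes that correct exactly $n-2k+1$ errors, for all $k$, in polynomial time? Can they be decoded efficiently at that radius?
\item Can the exponent of the running time be made independent of $\eps$? In the decoder, the dependence comes from the $r$ guessed positions.
\item How far beyond the half-Singleton bound can one list decode in polynomial time when the symbols are permuted? The weights in Construction~\ref{con:dec} meet the requirement of soft-decision decoding just above $2k$ symbols, so a further idea is needed.
\end{itemize}

\appendix

\section{Deferred proofs}\label{app}

\subsection{Proof of Lemma~\ref{lem:newton}}

The function $\varphi_P$ is a minimum of finitely many affine functions, whose slopes are the exponents that occur in $P$. Its slope just left of $\ell$ is the largest exponent attaining the minimum at $\ell$, and its slope just right of $\ell$ is the smallest such exponent. This proves (a).

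The inequality in (b) follows from $v(P_a+Q_a)\ge\min(v(P_a),v(Q_a))$. For the second statement, expand
\[
P\big((t-\theta)^\ell X\big)=\sum_s(t-\theta)^s\,p_s(X),\qquad p_s\in\F[X].
\]
The first nonzero term has $s=\varphi_P(\ell)$ and $p_s=\ini_\ell P$, and each $p_s$ depends additively on $P$.

For (c), write $\beta=(t-\theta)^\ell\beta'$, where $\beta'$ is a power series with constant term $\lc(\beta)$. Substitute $X=\beta'$ in the expansion above. No power of $t-\theta$ below $\varphi_P(\ell)$ occurs in $P(\beta)$, and the coefficient of that power is $(\ini_\ell P)(\lc(\beta))$.

For (d), the elements of valuation $\ell$ at which $P$ cancels give distinct nonzero roots of $\ini_\ell P$. There are at most $\spr(\ini_\ell P)$ of them. By (a), these spreads sum to at most $k-1$. \qed

\subsection{Proof of Lemma~\ref{lem:generic}}

A \emph{type} consists of integers $0\le u_1,u_2<k$ and $0\le d_1,d_2<2b$, and sets $A_1,A_2,A_3\subseteq[b]$, such that $A_3$ is disjoint from $A_1\cup A_2$ and
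\[
|A_1|\le d_1,\qquad|A_2|\le d_2,\qquad|A_1|+|A_2|+|A_3|\ge d_1+d_2+2 .
\]
There are at most $4k^2b^28^b$ types. Given a type and a tuple $(\gamma_1,\dots,\gamma_b)\in\F^b$, put $Z_s=\prod_{a\in A_s}(X-\gamma_a)$ for $s=1,2$, and
\[
\mathcal V=\big\{X^{u_1}Z_1R_1+X^{u_2}Z_2R_2:\ \deg R_s\le d_s-|A_s|\big\}.
\]
Then $\dim\mathcal V\le d_1+d_2+2-|A_1|-|A_2|\le|A_3|$. The tuple \emph{passes} the type if no nonzero member of $\mathcal V$ vanishes at all $\gamma_a$ with $a\in A_3$. This can be checked by linear algebra.

A tuple of distinct nonzero elements that passes all types forms a generic set. Indeed, suppose that $P,Q$ violate Definition~\ref{def:generic}. The left side there is at most $2b$, so both spreads are less than $2b$. Let $u_1,u_2$ be the smallest exponents of $P,Q$, let $d_1,d_2$ be their spreads, and let $A_1,A_2,A_3$ index the elements counted by the three indicators. This is a type, and $P-Q$ is a nonzero member of $\mathcal V$ that vanishes at $\gamma_a$ for all $a\in A_3$.

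Now choose the tuple uniformly at random, and fix a type. Reveal the coordinates outside $A_3$, which determine $\mathcal V$. Then reveal the coordinates in $A_3$ one at a time, and track the subspace of $\mathcal V$ that vanishes at those revealed so far. While this subspace is nonzero, it contains a nonzero polynomial of degree less than $k+2b$. The next coordinate therefore lowers its dimension, except with probability at most $(k+2b)/|\F|$. Since $\dim\mathcal V\le|A_3|$, the tuple fails the type with probability at most $b(k+2b)/|\F|$.

The tuple has a zero or repeated entry with probability at most $b^2/|\F|$. By a union bound, a good tuple exists when $|\F|\ge C_bk^3$, for a suitable $C_b=2^{O(b)}$. We find one by testing all $|\F|^b$ tuples against all types. \qed

\end{document}
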